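# The four-dimensional division algebras over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to isotopy, all four-dimensional (not necessarily associative) division algebras over $\mathbb F_q$ for every prime power $q\ge19$. They form five explicit families, for which we give complete invariants. In particular, for a prime $p\ge 19$ there are exactly $(p+1)^2(p^2-2p+5)/8+(p-1)^2$ semifield planes of order $p^4$. We also show that, for every $q$, a commutative four-dimensional division algebra over $\mathbb F_q$ is isotopic to a field or to Dickson's semifield.

## 1. Introduction

Put $k=\mathbb F_q$, $K=\mathbb F_{q^2}$ and $L=\mathbb F_{q^4}$. An *algebra* is a $k$-bilinear map $A\times B\to C$ between spaces of equal dimension. It is a *division algebra* if it has no zero divisors. An *isotopy* is a triple of $k$-linear changes of coordinates in $A,B,C$.

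Every finite division algebra is isotopic to one with an identity, called a semifield. For prime $q$, isotopy classes correspond to isomorphism classes of semifield planes [Al]. For other $q$, one also identifies twists by $\operatorname{Aut}k$.

Permuting the three factors of the associated trilinear form on $A\times B\times C^*$ gives the *Knuth derivatives*, which are again division algebras [Kn]. Exchanging $B$ and $C^*$ gives the *transpose*.

### Previous results

Two-dimensional semifields are fields (Dickson [Di]). Three-dimensional ones are fields or twisted fields (Menichetti [M1]). Menichetti [M2] asserted the same for every prime dimension and large $q$, but Nagy and Zhou [NZ] recently disproved this in all prime dimensions $\ge5$.

In dimension four the following was known.

- Computer classifications exist for $q\le7$ [Kl, De, CRR1, CRR2]. Larger orders are described in [GLPS] as out of reach at present.
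- Cardinali, Polverino and Trombetti [CPT] classified the algebras with a nucleus of order $q^2$.
- Lavrauw and Sheekey [LS] showed by computer that, for $q\le9$, a commutative algebra is isotopic to a field or, if $q$ is odd, to Dickson's semifield.

### The five families

For $z\in K$ write $\bar z=z^q$ and $Nz=z\bar z$. For $z\in L$ write $z_i=z^{q^i}$, with indices modulo 4, and $N_Lz=z_0z_1z_2z_3$.

Families II–IV are products on $K^2$. Their parameters include $\mu\in K$ with $m:=N\mu\ne1$, and $\rho\in K\setminus k$. Put
$$\alpha=\bar\mu\bar\rho,\qquad \beta=\rho+m\bar\rho .$$

**I.** On $L$, for $N_L\omega\neq1$: $\quad x\cdot y=x_0y_0-\omega x_3y_2$.

**II.** $\quad (u,v)\cdot(y_0,y_1)=\big(\bar vy_0-(u+\mu\bar u)y_1,\ \ vy_1-(\alpha u+\rho\bar u)y_0\big)$.

**III.** Put $e=\bar uy_0$, $g=u\bar y_1$, $g_0=\dfrac{e-g}{1-\rho}$, $g_1=\dfrac{g-\rho e}{1-\rho}$, and
$$(u,v)\cdot(y_0,y_1)=\big(\bar vy_0-uy_1-\mu(\rho\bar g_0+\bar g_1),\ \ vy_1-\alpha uy_0-\rho g_0-\bar\rho g_1\big).$$

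**IV.** Let $\gamma\in K$ with $n:=N\gamma\notin\{0,1,m\}$. Let $\eta\in\{0,1\}$, with $\eta=1$ if $\mu=0$. Put $\delta=n\rho+m\bar\rho$ and
$$e=u\bar u'-\gamma\bar uu',\quad g=vu'-uv',\quad g_0=\frac{e-\eta g}{(1-n)(1-\eta\rho)},\quad g_1=\frac{g-\eta\rho e}{(1-n)(1-\eta\rho)},$$
$$r=\bar uv'-\bar\gamma v\bar u',\qquad s=\bar vv'-\alpha uu'-\bar\gamma\bar\alpha\bar u\bar u'.$$
The product is
$$(u,v)\cdot(u',v')=\big(r-(1-n)\bar\mu(\eta\bar\rho g_0+g_1),\ \ s-\bar\gamma(\beta g_0+\eta\bar\beta g_1)-\bar\delta\bar g_0-\eta\delta\bar g_1\big).$$

**V.** On $L$, let $\gamma,\tau\in L^*$ with $n:=N_L\gamma\ne1$ and $N_L\tau\notin\{n,n^2\}$. Put $r_i=x_iy_{i+1}-\gamma_ix_{i+1}y_i$ and
$$x\cdot y=(n-1)x_0y_2+\gamma_1\tau_0r_0+\frac n{\tau_3}r_1+\frac{\tau_2}{\gamma_2}r_2+\frac{\gamma_0\gamma_1}{\tau_1}r_3 .$$

Family I consists of the field and Albert's twisted fields. Families I and II recover [CPT]. Family III with $\mu=0$ is quadratic over a weak nucleus in the sense of [Kn]. I have not found the general families III–V in the literature.

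### Results

Put
$$[\rho]=\{\rho,\bar\rho,\rho^{-1},\bar\rho^{-1}\},\qquad \langle\rho\rangle=k^*\rho\cup k^*\bar\rho,$$
$$\nu_1=\lfloor (q-1)/2\rfloor,\qquad \nu_2=\lfloor q^2/4\rfloor,\qquad \nu_3=\lceil q/2\rceil .$$
In the table, an exponent $\pm1$ means "up to (simultaneous) inversion".

| Algebras | Complete invariant | Number of classes |
|---|---|---|
| I, $\omega=0$ | none | $1$ |
| I, $\omega\ne0$ † | $N_L\omega$ | $3(q-2)$ |
| II, $\mu=0$ | $\langle\rho\rangle$ | $\nu_3$ |
| II, $\mu\ne0$ † | $m^{\pm1},\ \langle\rho\rangle$ | $3\nu_1\nu_3$ |
| III, $\mu=0$ | $[\rho]$ | $\nu_2$ |
| III, $\mu\ne0$ | $m^{\pm1},\ [\rho]$ | $\nu_1\nu_2$ |
| IV, $\mu=0$ ‡ | $n^{\pm1},\ [\rho]$ | $2\nu_1\nu_2$ |
| IV, $\mu\ne0,\ \eta=1$ | $(m,n)^{\pm1},\ [\rho]$ | $\binom{q-2}2\nu_2$ |
| IV, $\mu\ne0,\ \eta=0$ | $(m,n)^{\pm1},\ \langle\rho\rangle$ | $\binom{q-2}2\nu_3$ |
| V | $N_L\gamma,\ N_L\tau$ | $(q-2)(q-3)$ |

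In rows marked †, each value of the invariant gives three classes: the algebra and its two cyclic Knuth derivatives. In the row marked ‡, each value gives two: the algebra and its transpose.

Let $M(x)$ be the matrix of $y\mapsto x\cdot y$. The *zero-divisor surface* is the quartic $X=\{\det M=0\}\subset\mathbb P(A)$.

**Theorem A.** *For every $q$, the table lists exactly once each isotopy class of four-dimensional division algebras over $\mathbb F_q$ for which $X$ is geometrically reducible. If $X$ is geometrically irreducible, then $q\le17$.*

*Hence the table is complete for $q\ge19$, and the number of isotopy classes is*
$$\frac{(q+1)^2(q^2-2q+5)}8+(q-1)^2\quad(q\text{ odd}),\qquad \frac{q(q+2)(q^2-2q+2)}8+(q-1)^2\quad(q\text{ even}).$$

Only $O(q^2)$ of these roughly $q^4/8$ classes are covered by [CPT].

**Theorem B.** *For every $q$, a commutative four-dimensional division algebra over $\mathbb F_q$ is isotopic to $\mathbb F_{q^4}$ or, if $q$ is odd, to Dickson's semifield*
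$$(u,v)(u',v')=(uv'+vu',\ vv'+\epsilon\bar u\bar u'),\qquad \epsilon\in K\text{ a nonsquare}.$$

Theorem B relies on the computation [LS] only for $q\le9$. Nothing else in the proofs uses a computer.

Some bound on $q$ is needed in Theorem A. For $q=2$ the table has 3 classes, which is the known total. For $q=3$ it has 20 of the 27 classes in [De]. We do not decide whether algebras with irreducible $X$ exist for $q\in\{8,9,11,13,16,17\}$.

### Method

The key idea comes from Anan'in [An]. He studies a linear family of $3\times3$ matrices through its determinantal cubic and its *focal map*, which sends a singular matrix to its kernel. Over an algebraically closed field, he recovers a generic three-dimensional algebra from the graph of this map. We apply this to quartic surfaces, where Frobenius symmetry allows us to list all possible focal maps.

Factoring the determinant for large $q$ goes back to Menichetti [M2]. Cokernel sheaves are a standard tool for determinantal hypersurfaces [Be].

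**Conventions.** Geometry takes place over $\bar k$, and a bar denotes the action of Frobenius on coefficients. An identification $A=K^2$ gives four independent linear coordinates $u,\bar u,v,\bar v$. An identification $A=L$ gives independent coordinates $x_0,\dots,x_3$, with $\bar x_i=x_{i+1}$.

## 2. The zero-divisor surface

Fix a four-dimensional division algebra, so that $X(k)=\varnothing$. By Chevalley–Warning, $\det M$ has no nonconstant factor of degree $\le3$ over $k$. Thus $\det M$ is irreducible over $k$, and $X$ is reduced. Points where $M$ has corank $\ge2$ are singular points of $X$.

Let $W\subset A^*\otimes B^*$ be the four-dimensional space spanned by the coordinates of the product. Define $\mathcal F$ by
$$0\to W\otimes\mathcal O(-1)\to B^*\otimes\mathcal O\to\mathcal F\to0 .$$
This is a Cohen–Macaulay sheaf on $X$ of generic rank one, with fibre $(\ker M(x))^*$ at $x$. Moreover
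$$H^0(\mathcal F)=B^*,\qquad \chi(\mathcal F(t))=2(t+1)(t+2).\tag{1}$$

**Lemma 1.** *If $X$ is geometrically irreducible, then it has at most rational double points and $q\le17$. If in addition $M$ is symmetric, then $q\le9$.*

*Proof.* Let $S$ be the minimal resolution of the normalization of $X$, and let $H$ be the pullback of a plane section. Then $S(k)=\varnothing$. Since $\omega_X$ is trivial, the canonical class of $S$ is $-D$ for an effective divisor $D$ defined over $k$. Here $D=0$ exactly when $X$ is normal with at most rational double points.

Suppose $D\ne0$. All plurigenera vanish, so $S$ is geometrically rational or is ruled over a curve of genus $g\ge1$. In the latter case the ruling is defined over $k$. Each possibility gives a $k$-point.

- A geometrically rational surface has $\#S(k)\equiv1 \pmod q$, by Weil's theorem [Ma, §27].
- If $g=1$, the base curve has a $k$-point. The fibre over it is a tree of smooth rational curves. Frobenius fixes a component or a node of this tree, so the fibre has a $k$-point.
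- If $g\ge2$, note that $D$ has degree 2 on a fibre. A horizontal component $\Sigma$ of $D$ satisfies $\Sigma\cdot(\Sigma-D)=2p_a(\Sigma)-2>0$, so its multiplicity in $D$ is not 1. It therefore has multiplicity 2, is the only horizontal component, and is defined over $k$. Adjunction for a general integral curve $H$ gives $H\cdot D\le6$, so $H\cdot\Sigma\le3$. The image of $\Sigma$ in $X$ is a point or a geometrically irreducible curve of genus $\le1$, and it has a $k$-point.

Hence $D=0$ and $S$ is a K3 surface. We have
$$0=\#S(k)=1+q^2+\operatorname{tr}(\mathrm{Fr}\mid H^2),$$
and the 22 eigenvalues have absolute value $q$ [Dl]. The class $H$ contributes $q$. The $r$ exceptional curves give $r$ further independent classes. They contribute trace zero, because Frobenius permutes them and fixes no singular point of $X$. Therefore
$$0\ge q^2+1-(20-r)q.\tag{2}$$

If $X$ is singular, then $r\ge2$. If $X$ is smooth, then $\mathcal F$ is a line bundle defined over $k$, and (1) gives $\mathcal F^2=4$ and $\mathcal F\cdot H=6$. Its class is thus independent of $H$ and gives a second eigenvalue $q$. In both cases $q^2-18q+1\le0$, so $q\le17$.

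Now let $M$ be symmetric. On the smooth locus $X^0$ of $X$, the adjugate matrix gives $\mathcal F^{\otimes2}\cong\mathcal O(3)$. Extend $\mathcal F|_{X^0}$ to a divisor $Y$ on $S$. Numerically $Y=\frac32H+\Delta$, where $\Delta$ is a rational combination of exceptional curves.

We may alter $\Delta$ by integral combinations. The exceptional curves form a basis of a definite lattice and have square $-2$. Rounding one Gram–Schmidt coordinate at a time, we can therefore arrange $-\Delta^2\le r/2$. Since $\mathcal F$ is reflexive and $Y\cdot H>0$, Riemann–Roch gives
$$4=h^0(X^0,\mathcal F)\ge h^0(S,Y)\ge2+\tfrac12\left(9-\tfrac r2\right).$$
So $r\ge10$, and (2) gives $q\le9$. ∎

**Lemma 2.** *If $X$ is geometrically reducible, then either it is the tetrahedron $x_0x_1x_2x_3=0$, or $X=Q\cup\bar Q$ for a geometrically irreducible quadric $Q$ over $K$. In the second case $E=Q\cap\bar Q$ is a reduced nodal curve of one of three types:*

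- *(a) two conjugate smooth conics meeting in two conjugate points;*
- *(b) a quadrilateral, which Frobenius rotates with order 4;*
- *(c) a quadrilateral, which Frobenius rotates with order 2.*

*In type (b), in suitable coordinates,*
$$Q:\ x_0x_2=\theta x_1x_3,\qquad \theta\in K^*,\quad N\theta\ne1.\tag{3}$$
*In types (a) and (c), in suitable coordinates,*
$$Q:\ v\bar v=\alpha u^2+\beta u\bar u+\bar\alpha\bar u^2,\qquad\beta\notin k,\tag{4}$$
*with $\alpha=0$ exactly in type (c). The quadric $Q$ is smooth along $E$, and it can be a cone only in type (a).*

*Proof.* The components of $X$ are conjugate. Four conjugate planes have no common point, since otherwise they would have a rational one. This gives the tetrahedron.

Otherwise $E$ is a connected quartic curve of arithmetic genus one without $k$-points. Each component has geometric genus $\le1$, so none is defined over $k$. If $E$ were supported on two conjugate lines, they would meet in a $k$-point. So $E$ consists of two conjugate smooth conics or of four distinct lines.

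In the case of four lines, $Q$ is not a cone, since the common point of the lines would be rational. So the lines form a quadrilateral. Frobenius fixes no side and no vertex, hence acts as a rotation. If it has order 4, conjugate coordinates dual to the vertices give (3).

In the remaining cases $E=\Omega\cup\bar\Omega$, where $\Omega$ is a possibly reducible conic over $K$, in a plane $\bar u=0$. Then $u\bar u$ belongs to the pencil spanned by $Q$ and $\bar Q$. Take a second generator of the pencil defined over $k$. It is anisotropic on $u=\bar u=0$, so it restricts there to a norm form $v\bar v$. This form has nondegenerate polarization in every characteristic. Splitting it off gives (4). The last assertion follows from the equations. ∎

Conversely, the quadrics (3) and (4) have no $k$-points, since such a point would lie on $E$.

## 3. The focal map

The *focal map* $\varphi:X\dashrightarrow\mathbb P(B)$ sends $x$ to $\ker M(x)$.

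**Lemma 3.**

1. *A bilinear form $b$ lies in $W$ if and only if $b(x,\varphi(x))=0$ on $X$. Thus $(X,\varphi)$ determines the algebra up to isotopy.*
2. *Let $Q$ be as in (3) or (4), and let $\psi:Q\dashrightarrow\mathbb P(B)$ be a rational map. Suppose a $k$-bilinear product satisfies $x\cdot\psi(x)=0$ on $Q$, and $M(x)$ is invertible for at least one $x$ over $\bar k$. Then the product is a division algebra, $X=Q\cup\bar Q$, and $\varphi|_Q=\psi$.*

*Proof.* (1) Regard $b$ as a row of linear forms in $x$. If it annihilates $\varphi$, then the quartic row $b\operatorname{adj}M$ vanishes on the reduced surface $X$. So $b\operatorname{adj}M=(\det M)\lambda$ for a constant row $\lambda$, and $b=\lambda M$. The converse is clear.

(2) The determinant is a nonzero quartic divisible by $Q$, and hence by $\bar Q$. ∎

Call the algebra *$A$-split* if $B$ and $C$ have $K$-vector space structures for which every $M(x)$ is $K$-linear. Equivalently, over $K$ the matrix $M$ is a direct sum of two conjugate $2\times2$ blocks. Define *$B$-split* and *$C$-split* by permuting the factors. Call the algebra *split* if at least one of the three conditions holds. These conditions say that one of the three nuclei contains $K$.

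If the algebra is $B$-split or $C$-split, then $M$ has corank $\ge2$ along a line of $\mathbb P(A)$ defined over $K$. Indeed, an eigenspace of the $K$-action on $A$ gives such a line.

**Lemma 4.** *If $X$ is a tetrahedron, the algebra is split. If moreover it is $A$-split, or $M$ is symmetric, then it is isotopic to $L$.*

*Proof.* Restrict $\mathcal F$ to a general plane. We get a torsion-free sheaf of rank one, with $\chi=4$, on four lines meeting in six nodes. At a node it is invertible if $M$ has corank 1. Otherwise it is locally the direct sum of its two branches.

Let $j$ be the number of edges of $X$ with generic corank 1. By conjugacy, $\varphi$ has the same degree $b$ on all four planes. Hence $4=4(b+1)-j$, and $j\in\{0,4\}$.

If $j=0$, then $\varphi$ is constant on each plane. So there are conjugate vectors $f_i$ with $x\cdot f_i=x_ic_i$ and $c_i\ne0$. These equations force the $f_i$ to be independent. Thus $x\cdot y=\sum x_iy_ic_i$, and the algebra is isotopic to $L$.

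An $A$-split algebra has blocks with determinants proportional to $x_0x_2$ and $x_1x_3$. It has corank $\ge2$ on the four edges $x_i=x_{i+1}=0$, so $j=0$.

Let $j=4$. The edges form Frobenius orbits of sizes 4 and 2, so $M$ has rank $\le2$ on the edge $x_1=x_3=0$. Thus $M=P+\bar P$, where $P=P(x_0,x_2)$ is a pencil over $K$ of rank $\le2$. By Kronecker's classification of pencils, for some $i\in\{0,1,2\}$ all members of $P$ map a fixed subspace of codimension $i$ into a fixed subspace of dimension $2-i$.

If $i=2$, the common kernel of $P$ is complementary to its conjugate, and the algebra is $C$-split. If $i=0$, the algebra is likewise $B$-split. For symmetric $M$, either condition confines $P$ to a $2\times2$ block, with $\bar P$ in the complementary block. The algebra is then $A$-split.

Suppose that only $i=1$ is possible. Then $P=c\,f+g\,\lambda$, with a constant column $c$, a constant row $\lambda$, and a row $f$ and column $g$ linear in $x_0,x_2$. The vector $c$ and the two coefficients of $g$ are independent. So are $\lambda$ and the two coefficients of $f$.

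Hence $c$ spans the intersection of the images of the nonzero members of $P$, and it can be chosen over $K$. The same holds for $\lambda$, and then for $f$ and $g$. Now
$$M=\begin{pmatrix}c&g&\bar c&\bar g\end{pmatrix}\begin{pmatrix}f\\ \lambda\\ \bar f\\ \bar\lambda\end{pmatrix}.$$
The determinant of the first factor is a quadratic form over $k$ dividing $\det M$. This is impossible. ∎

### Two quadrics

Now let $X=Q\cup\bar Q$. Let $\mathcal F_1,\mathcal F_2$ be the restrictions of $\mathcal F$ to $Q,\bar Q$, modulo torsion. Then $\mathcal F\subset\mathcal F_1\oplus\mathcal F_2$. Put
$$\mathcal N_1=\ker(\mathcal F\to\mathcal F_2),\qquad \mathcal N_2=\ker(\mathcal F\to\mathcal F_1),\qquad \mathcal G=\mathcal F/(\mathcal N_1\oplus\mathcal N_2).$$
The sheaf $\mathcal G=\mathcal F_i/\mathcal N_i$ is an $\mathcal O_E$-module defined over $k$, and $\mathcal F=\mathcal F_1\times_{\mathcal G}\mathcal F_2$.

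By the depth lemma, $\mathcal N_1$ is reflexive of rank one on $Q$. Multiplication by the equation of $\bar Q$ gives $\mathcal N_1\subset\mathcal F_1\subset\mathcal N_1(E)$. Taking the reflexive hull of $\mathcal F_1$, we obtain
$$\mathcal F_1=I_Z\mathcal L,\qquad\mathcal L=\mathcal N_1(\Gamma),$$
where $\Gamma=\operatorname{supp}\mathcal G$ is a union of components of $E$, and $Z\subset\Gamma$ is a finite subscheme. The coordinates of $\varphi|_Q$ are sections of $\mathcal L$ that generate $I_Z\mathcal L$.

The fibre product description has two consequences.

- At a general point of a component of $E$ outside $\Gamma$, we have $\mathcal F=\mathcal F_1\oplus\mathcal F_2$. There $M$ has corank 2, and $\varphi|_Q$ and $\varphi|_{\bar Q}$ take different values.
- Along $\Gamma$ the generic corank is 1, because $\mathcal O_Q\times_{\mathcal O_E}\mathcal O_{\bar Q}=\mathcal O_X$. If $\Gamma=E$, the points of $E$ with corank $\ge2$ are exactly those of $Z\cup\bar Z$.

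In particular, the transpose has the same $\Gamma$. Let $\mathcal L'$ and $\varphi'$ be its sheaf and focal map. The coordinates of $\varphi$ have no common divisor on $Q$, and neither do those of $\varphi'$. So on $Q$
$$\operatorname{adj}M=h\,\varphi\,\varphi'^{\,T},\tag{5}$$
where $h$ is a nonzero regular section vanishing on $E-\Gamma$. For smooth $Q$ it follows that
$$\text{the class }\ (3,3)-\mathcal L-\mathcal L'-(E-\Gamma)\ \text{ is effective.}\tag{6}$$

If $Q$ is a cone and $|a-b|\le1$, let $\mathcal O(a,b)$ denote the reflexive sheaf of $a+b$ lines. Then $\chi(\mathcal O(a,b))=(a+1)(b+1)$, as on a smooth quadric. In both cases $\mathcal O(0,-1)$ has no cohomology.

**Proposition 5.** *The algebra is $A$-split if and only if $\Gamma=\varnothing$. It is non-split if and only if $\Gamma=E$. In the latter case, after labelling the rulings suitably,*
$$\mathcal L=\mathcal O(2,1),\qquad \operatorname{length}Z=2,\qquad B^*=H^0(\mathcal G)=H^0(I_Z\mathcal L).$$

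*Proof.* If $\Gamma=\varnothing$, then $\mathcal F=\mathcal N_1\oplus\mathcal N_2$. Its sections and their linear relations split accordingly, so the algebra is $A$-split. The converse is clear.

Write $\mathcal N_1=\mathcal O(a,b)$, and let $\Gamma$ have class $(i,j)$. The sheaves $\mathcal F_1$ and $\mathcal F_2$ are conjugate, so they have the same Hilbert polynomial. Thus $\chi(\mathcal F(t))=\chi(\mathcal N_1(t))+\chi(\mathcal F_1(t))$, and (1) gives
$$2(a+b)+i+j=2,\qquad \operatorname{length}Z=ab+(a+i)(b+j).\tag{7}$$

Suppose $\Gamma\ne\varnothing,E$. Since $\Gamma$ is Frobenius-stable, it is a pair of opposite sides in type (c). Say $(i,j)=(2,0)$. Then (7) gives $b=-a$ and $\operatorname{length}Z=-2a(a+1)$. So $Z=\varnothing$, and $\mathcal L$ is $\mathcal O(2,0)$ or $\mathcal O(1,1)$. The same holds for $\mathcal L'$, and by (6) they are not both $\mathcal O(1,1)$.

After transposing if necessary, $\mathcal L=\mathcal O(2,0)$ and $\mathcal N_1=\mathcal O_Q$. Since $H^1(\mathcal N_2)=0$, the map $B^*\to H^0(\mathcal L)$ is onto. Therefore $\varphi(Q)$ is a smooth conic, and the fibres of $\varphi|_Q$ are lines. So the matrix of $x\mapsto x\cdot y$ has corank $\ge2$ for $y$ on a smooth conic.

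Apply Lemmas 1 and 2 to the opposite algebra. Its surface is singular along a smooth conic, so it has type (a). Its curve $\Gamma$ omits that conic, and hence is empty. The original algebra is therefore split.

Finally suppose $\Gamma=E$. Then $M$ has corank $\ge2$ at only finitely many points, so the algebra is non-split. Now (7) gives $a+b=-1$ and $\operatorname{length}Z=2-2a(a+1)$. Hence $\{a,b\}=\{0,-1\}$, and the $\mathcal N_i$ have no cohomology. The remaining assertions follow. ∎

## 4. Rulings and split algebras

Let $X=Q\cup\bar Q$, and suppose the algebra is $A$-split or non-split. In both cases $Q$ has a distinguished ruling $\mathcal O(1,0)$ defined over $K$.

In the non-split case it is $\mathcal L(-1)$. In the $A$-split case it is given by the kernel of the $2\times2$ block with determinant $Q$. There $\varphi|_Q$ is the ruling map onto a $K$-line of $\mathbb P(B)$ skew to its conjugate. By Lemma 3, these $A$-split algebras are classified by quadrics with a $K$-rational ruling, up to $k$-projectivities and conjugation.

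### Type (b)

Let $e_i$ be the vertices dual to the $x_i$, and let $\ell_i$ be the side $e_ie_{i+1}$. Exactly one of the two quadrics has $\ell_0,\ell_2$ in its distinguished ruling; call it $Q$. There is a basis $a_0,a_1$ of $H^0(\mathcal O(1,0))$ with
$$x_2a_0=x_1a_1,\qquad x_0a_1=\theta x_3a_0.\tag{8}$$

The coordinate $x_0$ is unique up to $x_0\mapsto\lambda x_i$ with $\lambda\in L^*$. Such changes conjugate $\theta$ and multiply it by arbitrary elements of norm one. So $N\theta$ is a complete invariant of the ruled quadric. Family I realizes each value, with $\theta=\omega_0\omega_2$.

### Types (a) and (c)

A *frame* consists of a choice of $Q$, a plane conic $\Omega$ with $E=\Omega\cup\bar\Omega$, and a point $p\in\Omega\cap\bar\Omega$. In type (c) we require that the line of the distinguished ruling through $p$ lie in $\Omega$. There are eight frames in each type.

A frame determines the coordinates $u,v$ of (4), up to factors in $K^*$, by
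$$\Omega\subset\{\bar u=0\},\qquad p=\{u=\bar u=\bar v=0\}.$$
The ruling line through $p$ is $\bar v=f_2=0$, where $f_2$ is a $K$-rational factor of the right side of (4). We normalize the factorization as
$$v\bar v=f_1f_2,\qquad f_1=u+\mu\bar u,\qquad f_2=\alpha u+\rho\bar u .$$
Comparing coefficients gives $\alpha=\bar\mu\bar\rho$ and $\beta=\rho+m\bar\rho$. Since $\beta-\bar\beta=(1-m)(\rho-\bar\rho)$, the condition $\beta\notin k$ means that $m\ne1$ and $\rho\notin k$. Type (c) is the case $\mu=0$.

There is a $K$-basis $a_0,a_1$ of $H^0(\mathcal O(1,0))$, unique up to a common factor, with
$$\bar va_0=f_1a_1,\qquad va_1=f_2a_0.\tag{9}$$
Here $a_1(p)=0$ and $a_0(\bar p)=0$.

Rescaling $u\mapsto\lambda u$ and $\bar v\mapsto\zeta\bar v$ has the effect
$$\mu\mapsto\mu\lambda/\bar\lambda,\qquad \rho\mapsto\rho\,N(\zeta/\lambda),\qquad a_0/a_1\mapsto(\lambda/\zeta)\,a_0/a_1.\tag{10}$$

Passing to the conjugate frame conjugates all parameters. Together with this, the following moves connect all eight frames. Each row is checked by substitution in (9).

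| Move | new $(u,v)$ | new $(a_0,a_1)$ | new $(\mu,\rho)$ |
|---|---|---|---|
| F1 | $(\bar u,\bar v)$ | $(a_1,\rho a_0)$ | $(\alpha/\rho,\ \rho)$ |
| F2, type (a) | $(\bar u,v)$ | $(a_0,\mu a_1)$ | $(1/\mu,\ m\bar\rho)$ |
| F3, type (c) | $(v,u)$ | $(\rho a_0,a_1)$ | $(0,\ 1/\rho)$ |

So the complete invariants of the ruled quadric are $\langle\rho\rangle$ and, if $\mu\ne0$, $m^{\pm1}$. By (9), the corresponding $A$-split algebra is II.

### All split algebras

Together with Lemma 4, this shows that the $A$-split algebras are exactly I and II.

For I with $\omega\ne0$ and II with $\mu\ne0$, the singular locus of $X$ contains no $K$-rational line. These algebras are therefore neither $B$-split nor $C$-split, and each gives three classes under cyclic permutation.

The field is split in all three ways. So is II with $\mu=0$: use the $K$-actions $(u,v)\mapsto(\lambda u,\bar\lambda v)$ and $(u,v)\mapsto(\lambda u,\lambda v)$. This proves that the first four rows of the table list the split algebras.

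## 5. Non-split algebras

By Proposition 5, $\mathcal G=I_{Z,E}\otimes\mathcal L$, where $Z$ has length 2. We identify each linear form on $B$ with the corresponding section of $\mathcal G$ and of $\mathcal L$. The identification with $H^0(\mathcal G)$ commutes with Frobenius.

Because $\mathcal O(0,-1)$ has no cohomology, a section of $\mathcal L$ is determined by its restriction to $E$. For the same reason, sections of $\mathcal O(1,0)$ on $\Omega$ extend uniquely to $Q$.

To check that a Frobenius-stable set of bilinear forms annihilates $\varphi$, it suffices to check this on $Q$. In §§5.1 and 5.3, the *value* of a bilinear form $b$ means $b(x,\varphi(x))/(u\bar u)$ on $Q$.

### 5.1. The case where $\mathcal G$ is not invertible

The points where $\mathcal G$ is not invertible form a Frobenius-stable set of nodes contained in $Z$. So the type is (a) or (c), and $Z=\{p,\bar p\}$. We use only frames with $p\in Z$.

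The sections $ua_i,\bar ua_i$ form a basis of $H^0(I_Z\mathcal L)$. Put $y_i=ua_i$. These sections of $\mathcal G$ are supported on $\Omega$ and satisfy $\bar vy_0=uy_1$ on $E$. Their conjugates are therefore supported on $\bar\Omega$ and satisfy $v\bar y_0=\bar u\bar y_1$. On $\bar\Omega$ we have $va_1=\rho\bar ua_0$, so for some $\kappa\in K^*$
$$\varphi:\quad(y_0,y_1,\bar y_0,\bar y_1)=(ua_0,\ ua_1,\ \kappa\bar ua_1,\ \kappa\rho\bar ua_0).\tag{11}$$

The rescaling (10), with $a_1$ fixed, multiplies $\kappa$ by $\bar\lambda/\bar\zeta$. A common rescaling of the $a_i$ preserves $N\kappa$. So in a given frame the complete invariants are $m$ and $\varrho=\rho N\kappa$, and we can normalize $\kappa=1$.

Moves F1 and F2 replace $\kappa$ by $1/(\rho\bar\kappa)$ and $1/(\mu\bar\rho\bar\kappa)$ respectively. They send $(m,\varrho)$ to $(m,1/\bar\varrho)$ and $(1/m,1/\varrho)$. Move F3 is excluded by the condition $p\in Z$. This gives the invariants listed for III.

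For $\kappa=1$, equations (9) and (11) give the following values.

| Form | Value | Value of the conjugate form |
|---|---|---|
| $e=\bar uy_0$ | $a_0$ | $a_1$ |
| $g=u\bar y_1$ | $\rho a_0$ | $a_1$ |
| $\bar vy_0-uy_1$ | $\mu a_1$ | $\alpha a_0$ |
| $vy_1-\alpha uy_0$ | $\rho a_0$ | $\rho a_1$ |

Consequently
$$g_0,\ \bar g_0,\ g_1,\ \bar g_1\quad\text{have values}\quad a_0,\ 0,\ 0,\ a_1.\tag{12}$$
Both components of III and their conjugates thus have value zero. Left multiplication by $(0,1)$ in III is the identity. By Lemma 3, III is a division algebra with focal map (11), and our algebra is isotopic to it.

### 5.2. Reduction when $\mathcal G$ is invertible

Now $Z$ is a Cartier divisor on $E$. The degrees of $\mathcal G$ on the components of $E$ are Frobenius-invariant and sum to 4. Call the algebra *balanced* if they are the degrees of $\mathcal O_E(1)$. This is automatic in types (a) and (b).

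In type (c), $\mathcal L$ has degrees $1,2,1,2$ on consecutive sides. Hence $Z$ consists of two non-nodal points on opposite sides. The algebra is balanced exactly when these are the sides where $\mathcal L$ has degree 2.

Transposition preserves the set $Z\cup\bar Z$, since this is the locus of corank $\ge2$. By (6), it replaces $\mathcal O(2,1)$ by $\mathcal O(1,2)$. So in type (c), exactly one of the algebra and its transpose is balanced. This accounts for ‡, and it remains to treat balanced algebras.

### 5.3. Balanced algebras of types (a) and (c)

Choose a $K$-isomorphism $\mathcal G|_\Omega\cong\mathcal O_\Omega(1)$, and use its conjugate on $\bar\Omega$. A section of $\mathcal G$ is then a pair of linear forms, one on each conic, which match at $p$ and $\bar p$ through conjugate gluing constants. So for some $\gamma\in K^*$, a basis of $H^0(\mathcal G)$ is
$$u'=(u,0),\quad \bar u'=(0,\bar u),\quad v'=(v,\bar\gamma v),\quad \bar v'=(\gamma\bar v,\bar v).\tag{13}$$
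Put $n=N\gamma$.

The inclusion $\mathcal G\subset\mathcal L|_E$ is multiplication by a section $c$ of $\mathcal O(1,0)$ on $\Omega$, and by a section $d$ on $\bar\Omega$. Matching at the nodes gives $c(p)=\bar\gamma d(p)$ and $d(\bar p)=\gamma c(\bar p)$. Therefore
$$c=\bar\gamma\xi a_0+\eta a_1,\qquad d=\xi a_0+\gamma\eta a_1,\qquad(\xi:\eta)\in\mathbb P^1(K).$$
Neither section vanishes on a whole component of its conic. In type (c) this forces $\xi\eta\ne0$.

The following formulas hold on $E$ by (9), and hence on $Q$:
$$\varphi:\quad\begin{aligned}u'&=uc,& v'&=a_0(\bar\gamma\xi v+\eta\alpha u+n\eta\rho\bar u),\\ \bar u'&=\bar ud,& \bar v'&=a_1(\gamma\eta\bar v+n\xi u+\xi\mu\bar u).\end{aligned}\tag{14}$$

**Invariants.** Changing the chosen isomorphism multiplies $\gamma$ by an arbitrary element of norm one, and preserves $(N\xi:N\eta)$. The rescaling (10) multiplies $\xi/\eta$ by $\zeta/\lambda$. If $\xi\eta\ne0$, the complete invariants in a given frame are therefore $m$, $n$ and $\varrho=\rho N(\eta/\xi)$.

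The changes of frame act as follows. For F3, note that $\mu=0$ gives $v'=\bar\gamma vd$ and $\bar v'=\gamma\bar vc$.

| Move | new $(c,d)$ | new $\gamma$ | new $(\xi:\eta)$ | new $(m,n,\varrho)$ |
|---|---|---|---|---|
| F1 | $(d,c)$ | $\bar\gamma$ | $(\eta:\xi/\rho)$ | $(m,n,1/\bar\varrho)$ |
| F2 | $(d,c)$ | $1/\gamma$ | $(\bar\gamma\xi:\gamma\eta/\mu)$ | $(1/m,1/n,\bar\varrho)$ |
| F3 | $(\bar\gamma d,\gamma c)$ | $1/\gamma$ | $(\xi/\rho:\eta)$ | $(0,1/n,\bar\varrho)$ |

Using F1 and rescaling, we normalize $\xi=1$ and $\eta\in\{0,1\}$. If $\eta=0$, the remaining moves are conjugation and F2, and rescaling multiplies $\rho$ by any element of $k^*$. This gives the invariants listed for IV.

**The product.** Let $e,g,r,s$ be as in IV. Substituting (14) and using (9) gives the following values.

| Form | Value | Value of the conjugate form |
|---|---|---|
| $e$ | $(1-n)a_0$ | $(1-n)\eta a_1$ |
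| $g$ | $(1-n)\eta\rho a_0$ | $(1-n)a_1$ |
| $r$ | $(1-n)\eta\alpha a_0$ | $(1-n)\mu a_1$ |
| $s$ | $\bar\gamma\beta a_0+\eta\delta a_1$ | $\delta a_0+\gamma\eta\beta a_1$ |

If $n=1$, the independent forms $g,\bar g,r,\bar r$ span $W$ by Lemma 3. They all vanish when $u=u'=0$, which contradicts the division property. So $n\ne1$.

The first two rows now give (12) again. The last two rows then show that both components of IV and their conjugates have value zero. These four forms are independent, because $e,g,r,s$ and their conjugates are. So they span $W$.

Finally, take $(u,v)=(0,1)$. The first component of IV becomes
$$-\bar\gamma\bar u'-\bar\mu\,\frac{1-\eta\bar\rho}{1-\eta\rho}\,u',$$
and the second becomes $v'$ plus a function of $u'$. This map is invertible exactly when $n\ne m$. Thus $n\ne m$ is necessary for the division property, and by Lemma 3 it is sufficient.

### 5.4. Type (b)

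Here $\mathcal G$ has degree one on each side. Choose a section $y_0$ over $L$ that vanishes at every vertex except $e_0$. Its conjugates $y_i$ form a basis of $H^0(\mathcal G)$. For some $\gamma\in L^*$,
$$y_{i+2}=y_{i+3}=0,\qquad x_iy_{i+1}=\gamma_ix_{i+1}y_i\qquad\text{on }\ell_i.\tag{15}$$
Put $n=N_L\gamma$.

On $Q$ we therefore have $y_1=x_1c$ and $y_3=x_3d$, with $c,d\in H^0(\mathcal O(1,0))$. Matching (15) at the vertices gives
$$c(e_0)=\gamma_0\gamma_3\,d(e_0),\qquad d(e_2)=\gamma_1\gamma_2\,c(e_2).$$
Now $a_1$ vanishes on $\ell_0$ while $c$ does not, and $a_0$ vanishes on $\ell_2$ while $d$ does not. So up to a common factor
$$c=\tau a_0+a_1,\qquad d=\frac{\tau a_0+na_1}{\gamma_0\gamma_3},\qquad\tau\in L^*.$$
Checking on $E$, we obtain
$$\varphi:\quad y_0=\frac{a_0(\tau x_0+n\theta x_3)}{\gamma_0},\quad y_1=x_1c,\quad y_2=\gamma_1a_1(\tau x_1+x_2),\quad y_3=x_3d.\tag{16}$$

The scheme $Z$ consists of the point $x_2/x_1=-\tau$ on $\ell_1$ and the point $x_0/x_3=-n\theta/\tau$ on $\ell_3$. Since $Z$ is defined over $K$,
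$$n\theta=\tau_0\tau_2.\tag{17}$$
The condition $N\theta\ne1$ therefore means $N_L\tau\ne n^2$.

Relabelling the vertices conjugates $\gamma$ and $\tau$. Rescaling $x$ and $y$ multiplies them by arbitrary independent elements of norm one, by Hilbert's Theorem 90. So $N_L\gamma$ and $N_L\tau$ are complete invariants.

Substitute (16), use (8), and divide by $x_1x_3$. This gives
$$(r_0,r_1,r_2,r_3)\mapsto(1-n)\Big(\theta a_0,\ 0,\ \frac{\tau a_1}{\gamma_0\gamma_3},\ 0\Big),$$
$$(x_0y_2,\ x_1y_3,\ x_2y_0,\ x_3y_1)\mapsto(\gamma_1\theta c,\ d,\ \gamma_3\theta d,\ c).$$

If $n=1$, the $r_i$ span $W$. But then the product $xy^q-\gamma x^qy$ has zero divisors, by Hilbert's Theorem 90. So $n\ne1$.

By (17), the four conjugates $\pi_0,\dots,\pi_3$ of the product V now annihilate $\varphi$. They are independent, because $x_iy_{i+2}$ occurs only in $\pi_i$. So they span $W$.

Consider the point $x=e_0+e_2$, which is not on $Q\cup\bar Q$. Modulo $y_1$ and $y_3$, we have $\pi_0\equiv(n-1)y_2$ and $\pi_2\equiv(n-1)y_0$. Also
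$$\pi_1=\gamma_1\gamma_2(\tau_2^{-1}-\tau_1)y_1+(n\tau_0^{-1}-\tau_3)y_3,$$
$$\pi_3=(n\tau_2^{-1}-\tau_1)y_1+\gamma_0\gamma_3(\tau_0^{-1}-\tau_3)y_3 .$$
The determinant of this last pair is $(n-1)(N_L\tau-n)/(\tau_0\tau_2)$. Thus $N_L\tau\ne n$ is necessary for the division property, and by Lemma 3 it is sufficient.

## 6. Proof of Theorem A

We have shown that every division algebra with reducible $X$ occurs in the table, and that all listed products are division algebras. We must still check that each product III–V falls into the case from which it was derived. The invariants of §5 then apply to it.

By Lemma 3, its focal map on $Q$ is (11), (14) or (16). The restriction of this map to $E$ is defined at the general point of every component and equals its own conjugate. This follows from the relations preceding (11), from (13), and from (15), respectively. Hence $\Gamma=E$, and the algebra is non-split.

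By Proposition 5, the displayed sections of $\mathcal O(2,1)$ then have no common divisor, and their restrictions to $E$ generate $\mathcal G$. For III, their base scheme is $\{p,\bar p\}$. For IV and V, the sheaf they generate is the balanced line bundle described by (13) or (15). So each product is in the normal form of its case, with its given parameters. The table therefore has no repetitions.

It remains to count the invariants.

- The set $k\setminus\{0,1\}$ has $\nu_1$ orbits under inversion.
- There are $(q^2-q)/2$ conjugate pairs in $K\setminus k$. Inversion fixes exactly the $\lfloor q/2\rfloor$ pairs of norm one. This gives $\nu_2$ classes $[\rho]$.
- The group $K^*/k^*$ is cyclic of order $q+1$, and conjugation acts on it by inversion. This gives $\nu_3$ classes $\langle\rho\rangle$.
- Simultaneous inversion acts freely on the $(q-2)(q-3)$ pairs of distinct elements $m,n\in k\setminus\{0,1\}$.

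The total is
$$(q-1)^2+(\nu_2+\nu_3)\left(1+3\nu_1+\binom{q-2}2\right),$$
which equals the stated formulas. Lemma 1 completes the proof. ∎

## 7. Proof of Theorem B

By [LS] we may assume $q\ge11$. Pass to the Knuth derivative for which $M$ is symmetric. By Lemma 1, $X$ is reducible. If $X$ is a tetrahedron, Lemma 4 gives the field. So let $X=Q\cup\bar Q$. Symmetry gives $\mathcal L'=\mathcal L$.

If $Q$ were smooth, the class in (6) would be one of
$$(1,1)-2(1,0),\qquad(3,1)-2(2,0),\qquad(3,1)-2(1,1),\qquad(3,3)-2(2,1).$$
None is effective, so $Q$ is a cone. Then $f_2=\alpha f_1$, that is, $\rho=m\bar\rho$. This implies $m^2=1$. Since $m\ne1$, we conclude that
$$q\text{ is odd},\qquad m=-1,\qquad\bar\rho=-\rho.\tag{18}$$
The type is (a), so $\Gamma$ is $\varnothing$ or $E$.

Suppose $\Gamma=E$. Then $h$ in (5) is a nonzero constant. So the support of $Z$ is the zero set of $\operatorname{adj}M$ on $E$, and it is Frobenius-stable. We exclude each possible family.

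- In IV with $\eta=0$, the support of $Z$ is $\{\bar p\}$, which is not stable.
- In IV with $\eta=1$, $Z$ consists of the point $\bar v/u=-\bar\gamma$ on $\Omega$ and the point $v/\bar u=-\rho\gamma$ on $\bar\Omega$. Stability would force $\rho=1$.
- In III, equation (9) lets us identify $a_0^2=v$ and $a_1^2=\alpha\bar v$. By (5) and (11), the diagonal entries of $\operatorname{adj}M$ indexed by $y_0$ and $\bar y_0$ restrict on $Q$ to $hu^2v$ and $h\alpha\bar u^2\bar v$, with $h\in K^*$. These entries are conjugate, so comparing them on $\bar\Omega$ gives $\bar h=h\alpha$. Hence $1=N\alpha=mN\rho=\rho^2$, contradicting $\rho\notin k$.

So $\Gamma=\varnothing$, and the algebra belongs to family II. Conditions (18) determine $m$ and $\langle\rho\rangle$, and hence a single isotopy class. Undoing the Knuth operation, there is at most one commutative class besides the field, and there is none when $q$ is even. For odd $q$, Dickson's semifield is commutative and is not isotopic to a field [Di, Kn], so it is that class. ∎
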